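\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dd}{\mathfrak{d}}

\title[Regularity for the fractional first eigenvalue]{Classical solutions and optimal planar regularity for the fractional first eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet problem for the first fractional eigenvalue, the infimum over all directions of the one-dimensional fractional Laplacians of order $2s$. Although this operator is totally degenerate, we prove an Evans--Krylov theorem for it in every dimension: for smooth data in a uniformly convex domain, viscosity solutions are $\mathcal C^{2s+\alpha}$ in the interior and solve the equation pointwise. In the plane we find the optimal regularity. For every $s\in(0,1)$ solutions are $\mathcal C^{1,s}$, and an explicit solution with smooth data is no better. Both estimates apply to the fractional convex envelope.

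\smallskip
\noindent\textbf{2020 AMS Subj. Class.} 35B65, 35R11, 35J70, 35D40
\end{abstract}

\maketitle

\section{Introduction}

This work concerns the interior regularity theory for the operator
\begin{equation}\label{operator}
\Lambda_1^s u(x)\coloneqq\inf_{\theta\in\mathbb S^{N-1}}\I_\theta u(x),
\qquad
\I_\theta u(x)\coloneqq\int_{\R}\frac{u(x+\tau\theta)-u(x)}{|\tau|^{1+2s}}\,d\tau,
\end{equation}
with $s\in(0,1)$ and $N\ge2$. Singular integrals are always principal values.

The operator \eqref{operator} plays for fractional convexity the role that the smallest eigenvalue of the Hessian plays for ordinary convexity. It is shown in \cite{DPQR} that the $s$-convex functions are those with $\Lambda_1^su\ge0$, and that the $s$-convex envelope of an exterior datum is the solution of $\Lambda_1^su=0$. The operator is also one of the fractional truncated Laplacians of \cite{BGT}. For $s>1/2$, the envelope is the large time limit of the evolution problem studied in \cite{BDQR}.

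The regularity of the local counterpart, $\lambda_1(D^2u)=f$, is well understood. With smooth data in a uniformly convex domain, solutions are $\mathcal C^{1,1}$ \cite{Krylov,Zhou}. For the convex envelope see also \cite{DF,OS}.

Much less is known for \eqref{operator}. The estimates in \cite[Theorem 1.2]{BDQR} and \cite[Proposition 7.1]{BGS} are H\"older estimates for $s>1/2$, with exponent at most $2s-1$, and the optimal regularity is left open in \cite{BDQR}. H\"older estimates for a related Isaacs operator appear in \cite{BGSi}. These exponents are below the order $2s$ of the equation, so they do not say whether the integrals in \eqref{operator} converge at a solution. The nonlocal Evans--Krylov theorem \cite{CS2} and the semiconvexity estimates of \cite{RTW} need uniform ellipticity. For the fractional Monge--Amp\`ere and $2$-Hessian equations, uniform ellipticity can be recovered when the right-hand side is positive \cite{CC,CGS}. This is not possible for \eqref{operator}, which sees a single line at each point.

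\medskip

We consider the problem
\begin{equation}\label{problem}
\begin{cases}
\Lambda_1^su=f&\text{in }\Omega,\\
u=g&\text{in }\R^N\setminus\Omega.
\end{cases}
\end{equation}
Here $\Omega$ is a bounded convex $\mathcal C^\infty$ domain whose principal curvatures are positive, and
\begin{equation}\label{hyp}
f\in\mathcal C^2(\overline\Omega),\qquad g\in\mathcal C^4(\R^N),\qquad |D^jg(x)|\le M_g(1+|x|)^{-j}\quad(0\le j\le4).
\end{equation}
For the existence and uniqueness of a viscosity solution $u\in\mathcal C(\R^N)$ we refer to \cite[Section 2]{DPQR}.

The first result says that the regularity of $u$ exceeds the order of the equation.

\begin{theorem}\label{thm:EK}
Let $N\ge2$, assume \eqref{hyp}, and let $u$ be the viscosity solution of \eqref{problem}. Then $u$ is locally Lipschitz in $\Omega$. If $s\ge1/2$, there is $\alpha=\alpha(N,s)>0$ such that
\[
u\in\mathcal C^{1,2s-1+\alpha}_{\rm loc}(\Omega).
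\]
Consequently $u$ is a classical solution for every $s\in(0,1)$: the function $(x,\theta)\mapsto\I_\theta u(x)$ is finite and continuous in $\Omega\times\mathbb S^{N-1}$, and $\min_\theta\I_\theta u(x)=f(x)$ for every $x\in\Omega$.
\end{theorem}

In the plane we determine the exact exponent, for all orders.

\begin{theorem}\label{thm:plane}
Let $N=2$ and $s\in(0,1)$, and assume \eqref{hyp}. Then the viscosity solution of \eqref{problem} belongs to $\mathcal C^{1,s}_{\rm loc}(\Omega)$.
\end{theorem}

In both theorems, the norm of $u$ on a compact set $\mathcal K\subset\Omega$ is bounded in terms of $N$, $s$, $\Omega$, $\mathcal K$, $\|f\|_{\mathcal C^2}$ and $M_g$. The case $f\equiv0$ gives the regularity of the $s$-convex envelope.

The last result shows that Theorem \ref{thm:plane} is optimal. It also shows that the $\mathcal C^{1,1}$ estimate of the local theory fails for every $s<1$, in every dimension.

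\begin{theorem}\label{thm:example}
For every $N\ge2$, $s\in(0,1)$ and $\Omega$ as above, there are a polynomial $f$ and a function $g\in\mathcal C_c^\infty(\R^N)$ such that the solution of \eqref{problem} is not in $\mathcal C^{1,\gamma}_{\rm loc}(\Omega)$ for any $\gamma>s$.
\end{theorem}

The exponent $1+s$ is also the optimal one in the obstacle problem for the fractional Laplacian \cite{CSS}. In our example there is indeed a free boundary, across which the minimizing direction jumps.

\medskip

Let us describe the proofs and their relation to earlier work. We first show that $u$ is semiconcave of every order $\beta<2$. The tool is a three-point maximum principle, as in \cite{IL} and, for nonlocal equations in the whole space, \cite{Mou}. Since $u-g$ behaves like $\operatorname{dist}(\cdot,\partial\Omega)^s$, the three points have to reach the boundary together. Moving them in this way, and gluing a boundary barrier to an interior one, are ideas from Krylov's method of quasi-derivatives for diffusions \cite{Krylov,Zhou}.

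What replaces ellipticity is the possibility of \emph{tilting} a minimizing line. A tilt of size $|e|$ raises $\I_\theta u$ by at most $C|e|^\beta$. By contrast, a singularity of order $2s$ running along the line would lower it by about $|e|^{2s}$. Second differences in the direction variable are also used, for a different purpose, in \cite{CGS}.

For Theorem \ref{thm:EK} we consider the convex body of directions in which the solution is flat at a given scale. We show that its volume doubles after a bounded number of scales, while tilting prevents it from degenerating. For Theorem \ref{thm:plane} we move two points along their own minimizing lines, at speeds that keep them on a common vertical line. Their vertical distance is then governed by the one-dimensional fractional Laplacian on a half-line, whose harmonic function $t_+^s$ produces the exponent.

\begin{remark}{\rm
Several questions are not settled here. For $N\ge3$ we do not find the optimal exponent, and if in addition $s<1/2$ we do not prove that $u$ is $\mathcal C^1$. The example has $f\not\equiv0$, so we do not claim that $\mathcal C^{1,s}$ is optimal for the envelope itself.}
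\end{remark}

Section \ref{sec:semi} contains the semiconcavity estimate and the tilting inequality. Theorems \ref{thm:EK}, \ref{thm:plane} and \ref{thm:example} are proved in Sections \ref{sec:EK}, \ref{sec:plane} and \ref{sec:example}, respectively.

The letters $c,C$ stand for positive constants that depend on the data and on the exponents already fixed, and $a\approx b$ means $ca\le b\le Ca$. We write
\[
k(\tau)\coloneqq|\tau|^{-1-2s},\qquad \delta v(x,h)\coloneqq v(x+h)+v(x-h)-2v(x).
\]
We use $\I_\theta$ for every $\theta\in\R^N$, so that $\I_{t\theta}=|t|^{2s}\I_\theta$.

\section{A one-sided estimate for second differences}\label{sec:semi}

It is convenient to work with
\[
v\coloneqq g-u,\qquad q(x,\theta)\coloneqq\I_\theta g(x)-|\theta|^{2s}f(x).
\]
The function $q$ is even and $2s$-homogeneous in $\theta$. By \eqref{hyp} it is $\mathcal C^2$ in $\overline\Omega\times(\R^N\setminus\{0\})$. The function $v$ is continuous, vanishes outside $\Omega$, and is a viscosity solution of $\sup_{|\theta|=1}\{\I_\theta v-q(\cdot,\theta)\}=0$ in $\Omega$.

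As in \cite[Lemma 3.3]{CS1}, the equation can be evaluated at contact points. To see this, shrink the neighborhood in which the test function is used, and apply Fatou's lemma and the compactness of the sphere. This gives the following two facts at $x\in\Omega$.
\begin{enumerate}
\item[(V1)] If a $\mathcal C^2$ function touches $v$ from below at $x$, then $\I_\theta v(x)\le q(x,\theta)$ for every $\theta$.
\item[(V2)] If a $\mathcal C^2$ function touches $v$ from above at $x$, then $\I_\theta v(x)\ge q(x,\theta)$ for some unit vector $\theta$.
\end{enumerate}

Fix $\psi\in\mathcal C^\infty(\R^N)$ with $\Omega=\{\psi>0\}$, $\psi\le1$ and $D^2\psi\le-cI$. Every power $\psi^a$ is extended by zero outside $\Omega$, and subscripts on $\psi$ denote directional derivatives. For $z\in\Omega$ and $\xi\in\R^N$ put
\[
\|\xi\|_z^2\coloneqq-\psi_{\xi\xi}(z)+\frac{\psi_\xi(z)^2}{2\psi(z)},\qquad r=r(z,\xi)\coloneqq\frac{\|\xi\|_z}{\sqrt{\psi(z)}}.
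\]
Then $c|\xi|\le\|\xi\|_z\le C|\xi|/\sqrt{\psi(z)}$ and, by concavity, $\psi(z\pm\xi)\le(1+2r)\psi(z)$. By Taylor's formula there is $r_*>0$ such that
\begin{equation}\label{local}
\psi(z+t\xi)\approx\psi(z),\qquad r(z+t\xi,\xi)\le Cr(z,\xi)\qquad\text{if } r(z,\xi)\le r_*,\ |t|\le1.
\end{equation}

Given $z\in\Omega$ and a unit vector $\theta$, we write
\[
z_\tau\coloneqq z+\tau\theta,\qquad J=(\tau_-,\tau_+)\coloneqq\{\tau\colon z_\tau\in\Omega\},\qquad d\coloneqq\min|\tau_\pm|,\qquad \ell\coloneqq|J|.
\]
On $J$ we have $\psi(z_\tau)=m(\tau)P(\tau)$, where $P(\tau)=(\tau-\tau_-)(\tau_+-\tau)$ and $-m$ is a second divided difference of $\tau\mapsto\psi(z_\tau)$. Hence $m\approx1$ and $|m'|+|m''|\le C$. In particular,
\[
\psi(z)\approx d\ell,\qquad d\le C\sqrt{\psi(z)}\le C\ell .
\]

We shall use Dyda's formula \cite[Theorem 1]{Dyda}. For $a>s-1$ and $|t|<1$,
\begin{equation}\label{dyda}
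\int_\R\big[(1-(t+\tau)^2)_+^a-(1-t^2)^a\big]k(\tau)\,d\tau=-\mathsf c_a\,{}_2F_1\big(s+\tfrac12,s-a;\tfrac12;t^2\big),
\end{equation}
where $\mathsf c_a=|\Gamma(-s)|\Gamma(a+1)/\Gamma(a+1-s)>0$.

\begin{lemma}\label{lem:powers}
The following estimates are uniform in $z\in\Omega$ and $|\theta|=1$.
\begin{enumerate}[(i)]
\item If $\sigma>0$, $-1<a<\sigma$ and $\varepsilon>0$, then
\[
\int_{|\tau|>\varepsilon d}\psi^a(z_\tau)|\tau|^{-1-\sigma}d\tau\le C_\varepsilon\,\psi^a(z)d^{-\sigma}.
\]
\item $\I_\theta\psi^s(z)\le-c$. Consequently $|v|\le C\psi^s$.
\item If $s-1<a<s$, then $\I_\theta\psi^a(z)\le-\psi^a(z)d^{-2s}(c-Cd^s)$. Consequently $\I_\theta(\psi^a+K_0\psi^s)\le-1$ in $\Omega$ for $K_0$ large.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume $\tau_-=-d$. Then $\psi(z_\tau)/\psi(z)\approx(1+\tau/d)(1-\tau/\tau_+)$. After division by $\psi^a(z)$, the range $\tau<\tau_+/2$ contributes at most $C_\varepsilon d^{-\sigma}$. The rest contributes at most $C(\tau_+/d)^a\tau_+^{-\sigma}\le Cd^{-\sigma}$.

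(ii) We have $\psi(z_\tau)\le\psi(z)+\psi_\theta(z)\tau-c\tau^2$, with equality at $\tau=0$. So the first claim follows from \eqref{dyda} with $a=s$. For $C$ large, (V2) then excludes a positive maximum of $v-C\psi^s$, and (V1) excludes a negative minimum of $v+C\psi^s$.

(iii) For these values of $a$, the hypergeometric series in \eqref{dyda} has positive coefficients and is comparable to $(1-t^2)^{a-2s}$. By scaling,
\[
\int_\R\big[P_+^a(\tau)-P^a(0)\big]k\,d\tau\le-cP^a(0)d^{-2s}.
\]
It remains to bound the integral of $P_+^a(\tau)[m^a(\tau)-m^a(0)]$ against $k$. This function vanishes at $0$, and its second derivative is at most $C\psi^a(z)/d$ in absolute value for $|\tau|\le d/2$. That range therefore gives $C\psi^a(z)d^{1-2s}$. For $|\tau|>d/2$ we use $|m^a(\tau)-m^a(0)|\le C|\tau|^s$ and (i) with $\sigma=s$, and obtain $C\psi^a(z)d^{-s}$. This proves the first claim. It implies $\I_\theta\psi^a\le C$, because $\psi(z)\ge cd^2$, and the second claim follows from (ii).
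\end{proof}

Next we transport a vector along a chord so that it becomes tangent to $\partial\Omega$ at both ends.

\begin{lemma}\label{lem:transport}
Let $\xi\in\R^N$ and $r=r(z,\xi)$. For $\tau\in J$ let $Y(\tau)=\xi+\nu(\tau)\theta$ minimize $\|\cdot\|_{z_\tau}$ over $\xi+\R\theta$. Then $\nu$ is smooth on $\overline J$, the vector $Y(\tau_\pm)$ is tangent to $\partial\Omega$ at $z_{\tau_\pm}$, and
\[
\|Y(\tau)\|_{z_\tau}\le(1+C|\tau|)\|\xi\|_z,\qquad|\nu(0)|\le Crd,\qquad|\nu'|\le Cr .
\]
Moreover, for $|\tau|\le d/2$ we have $\|\xi\|_{z_\tau}\approx\|\xi\|_z$ and $\big|\partial_\tau^j\|\xi\|_{z_\tau}\big|\le Cd^{-j}\|\xi\|_z$ for $j=1,2$.
\end{lemma}

\begin{proof}
With all derivatives of $\psi$ evaluated at $z_\tau$, the minimizer is determined by
\begin{equation}\label{EL}
\psi_Y\psi_\theta-2\psi\psi_{Y\theta}=0 .
\end{equation}
This is a linear equation for $\nu$ with coefficient $\mathcal D=\psi_\theta^2-2\psi\psi_{\theta\theta}$. By uniform concavity, $\mathcal D\approx\ell^2$ on $\overline J$. Hence $\nu$ is smooth on $\overline J$, and $\psi_Y=0$ at the endpoints.

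By minimality and \eqref{EL},
\[
\frac{d}{d\tau}\|Y\|^2_{z_\tau}=-\psi_{YY\theta}-\frac{\psi_Y}{2\psi^2}\big(\psi_Y\psi_\theta-2\psi\psi_{Y\theta}\big)=-\psi_{YY\theta}.
\]
The first bound follows from Gronwall's inequality. The second holds because $|\nu(0)|\|\theta\|_z\le\|\xi\|_z$ and $\|\theta\|_z^2=\mathcal D/(2\psi)\approx\psi(z)/d^2$. Differentiating \eqref{EL}, we find
\[
\mathcal D\nu'=\psi_\theta\psi_{Y\theta}+2\psi\psi_{Y\theta\theta}-\psi_Y\psi_{\theta\theta}.
\]
Since $|\psi_\theta|+\sqrt\psi\le C\ell$ on $J$, the right-hand side is at most $C\ell\|Y\|_{z_\tau}$ in absolute value. Thus $|\nu'|\le C\|\xi\|_z/\ell\le Cr$.

Finally, for $|\tau|\le d/2$ and $j=1,2$ we have
\[
\psi(z_\tau)\approx\psi(z),\qquad|\partial_\tau^j\psi|\le Cd^{-j}\psi(z),\qquad|\partial^j_\tau\psi_\xi|\le C|\xi|\le Cd^{-j}\sqrt{\psi(z)}\,|\xi|.
\]
The last assertion follows from these bounds and the definition of the norm.
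\end{proof}

We extend $\nu$ to $\R$ so that it is constant on each side of $J$. Given a cutoff $0\le\zeta\le1$ that equals $1$ near $\tau=0$ and vanishes outside $J$, we set
\begin{equation}\label{coupling}
X(\tau)\coloneqq\zeta\xi+(1-\zeta)Y(\tau)=\xi+\mu(\tau)\theta,\qquad\mu\coloneqq(1-\zeta)\nu .
\end{equation}
For $\tau\notin J$, the three points $z_\tau$ and $z_\tau\pm X(\tau)$ lie on or beyond a supporting hyperplane of $\Omega$. Hence $v$ vanishes at all of them.

\begin{lemma}\label{lem:barrier}
Let $s-1<a<s$ and $1\le\beta<2$. Let $\zeta(\tau)=\chi(\tau/(\varepsilon_0d))$, where $\chi$ is a smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For every small $\varepsilon_0$ there is $\eta_0>0$ such that, if $\psi(z)\le\eta_0$,
\[
\int_\R\Big[\psi^a(z_\tau)\|X(\tau)\|_{z_\tau}^\beta-\psi^a(z)\|\xi\|_z^\beta\Big]k\,d\tau\le-c\,\psi^a(z)\|\xi\|_z^\beta\,d^{-2s}.
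\]
Here the first term in the bracket is zero for $\tau\notin J$.
\end{lemma}

\begin{proof}
By convexity and Lemma \ref{lem:transport},
\[
\|X\|_{z_\tau}^\beta\le\|\xi\|_z^\beta+\zeta\big(\|\xi\|^\beta_{z_\tau}-\|\xi\|_z^\beta\big)+C(1-\zeta)|\tau|^s\|\xi\|_z^\beta .
\]
Multiply by $\psi^a(z_\tau)$. The first term is handled by Lemma \ref{lem:powers}(iii), and the third by Lemma \ref{lem:powers}(i). For the second we use the evenness of $\zeta$ and the last assertion of Lemma \ref{lem:transport}. The integral is therefore at most
\[
-\psi^a(z)\|\xi\|_z^\beta\, d^{-2s}\big(c-C\varepsilon_0^{2-2s}-C_{\varepsilon_0}d^s\big).
\]
Since $d\le C\sqrt{\eta_0}$, the lemma follows.
\end{proof}

We can now prove the main estimate of this section.

\begin{proposition}\label{prop:semi}
For every $\beta\in[1,2)$, $z\in\Omega$ and $\xi\in\R^N$,
\begin{gather}
\delta v(z,\xi)\ge-C\psi(z)^s\,r(z,\xi)^\beta,\label{semi}\\
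|v(z+\xi)-v(z)|\le C\psi(z)^s\,r(z,\xi).\label{lip}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: a reduction.} It is enough to show that \eqref{semi} holds for a given $\beta\in[1,2)$ whenever
\begin{equation}\label{first}
|v(z+\xi)-v(z-\xi)|\le C\psi(z)^s\big(r^{\beta-1}+r\big)\qquad\text{for all }z\in\Omega,\ \xi\in\R^N.
\end{equation}
To see this, note that Lemma \ref{lem:powers}(ii) gives
\begin{equation}\label{zero}
|v(z\pm\xi)|\le C\psi(z)^s(1+r)^s .
\end{equation}
So \eqref{first} holds for $\beta=1$, and both \eqref{lip} and \eqref{first} hold when $r$ is bounded below.

Suppose that \eqref{semi} is known for some $\beta$, and take $\xi$ with $r(z,\xi)=r_*$. By \eqref{local}, the function $\varphi(t)=v(z+t\xi)/\psi(z)^s$ is bounded on $[-1,1]$ and satisfies
\[
\varphi(t+h)-\varphi(t)\le\tfrac12\big[\varphi(t+2h)-\varphi(t)\big]+C|h|^\beta .
\]
We iterate this for both signs of $h$. If $\beta=1$, it follows that $\varphi$ has modulus of continuity $C|h|\log(1/|h|)$ near $0$. This gives \eqref{first}, and hence \eqref{semi}, for every $\beta<2$. If $\beta>1$, it follows that $\varphi$ is Lipschitz near $0$, which gives \eqref{lip}.

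From now on we assume \eqref{first}.

\smallskip
\emph{Step 2: the barrier.} Let $\kappa=1-\beta/2$ and consider three exponents in $(s-1,s)$:
\[
a_1=s-1+\kappa,\qquad a_2=s-\kappa/3,\qquad a_3=s-1+\kappa/3 .
\]
Fix $\varepsilon_0,\eta_0$ for which Lemma \ref{lem:barrier} holds with $a_1$ and with $a_2$. Let $\Theta=\psi^{a_3}+K_0\psi^s$ be as in Lemma \ref{lem:powers}(iii), and define
\[
\B_1(z,\xi)\coloneqq\Lambda\big(\eta\psi^{a_1}+\psi^{a_2}\big)(z)\,\|\xi\|_z^\beta,\qquad\B_2(z,\xi)\coloneqq\Theta(z)|\xi|^\beta .
\]
Choose $\Lambda$, independent of $\eta$, such that $\B_2<\B_1$ when $\psi(z)\ge\eta_0$ and $\xi\ne0$.

There is $C_1$, independent of $\eta$, such that $\|\xi\|_{z}\le C_1|\xi|/\sqrt\eta$ if $\psi(z)\ge\eta/4$, and $\|Y(\tau)\|_{z_\tau}\le C_1|\xi|/\sqrt\eta$ on $J$ if $\psi(z)\ge\eta$. Since $a_1>a_3$ and $a_2-a_3-\beta/2=\kappa/3$, we can fix $\eta<\eta_0$ so small that
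\begin{equation}\label{glue}
\B_1(z',X)\le2\Lambda C_1^\beta\eta^{\kappa/3}\psi^{a_3}(z')|\xi|^\beta\le\tfrac12\B_2(z',\xi)
\end{equation}
whenever $0<\psi(z')\le\eta$ and $\|X\|_{z'}\le C_1|\xi|/\sqrt\eta$. Set
\[
\B\coloneqq\B_1\ \text{ if }0<\psi(z)\le\eta,\qquad\B\coloneqq\min\{\B_1,\B_2\}\ \text{ if }\psi(z)>\eta,
\]
and $\B\coloneqq0$ for $z\notin\Omega$. By \eqref{glue}, $\B$ is continuous in $\Omega\times\R^N$. Moreover $\B\approx\psi^sr^\beta$.

\smallskip
\emph{Step 3: the maximum point.} We claim that $\Phi\coloneqq-\delta v-K\B\le0$ in $\Omega\times\R^N$ if $K$ is large. This will prove \eqref{semi}.

Suppose that $\sup\Phi>0$. By \eqref{zero}, $r\le CK^{-1/\beta}$ wherever $\Phi>0$. Using \eqref{zero} again and the continuity of $v$, we see that $\{\Phi\ge\frac12\sup\Phi\}$ is a compact subset of $\Omega\times(\R^N\setminus\{0\})$.

Let $v^\varepsilon$ and $v_\varepsilon$ be the sup- and inf-convolutions of $v$. For small $\varepsilon$, the function
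\[
2v^\varepsilon(z)-v_\varepsilon(z+\xi)-v_\varepsilon(z-\xi)-K\B(z,\xi)
\]
attains a positive maximum at a point $(z,\xi)$ of that compact set. For this fixed $\xi$, the first three terms are semiconvex in $z$, and their sum is touched from above by a smooth function. Hence each of them is touched by paraboloids from both sides at this point.

We apply (V1) and (V2) at the nearby points where the convolutions are attained. This gives a unit vector $\theta$ with
\begin{equation}\label{three}
2\I_\theta v^\varepsilon(z)-\I_\theta v_\varepsilon(z+\xi)-\I_\theta v_\varepsilon(z-\xi)\ge-C|\xi|^2-o(1).
\end{equation}
Here $o(1)\to0$ as $\varepsilon\to0$, with $K$ fixed.

\smallskip
\emph{Step 4: the choice of the cutoff.} We choose $\zeta$ in \eqref{coupling} in such a way that
\begin{equation}\label{gain}
\int_\R\big[\B(z_\tau,X(\tau))-\B(z,\xi)\big]k\,d\tau\le-c\,\psi(z)^sr^\beta d^{-2s}.
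\end{equation}

If $\B(z,\xi)=\B_1(z,\xi)$, then $\psi(z)<\eta_0$. We take $\zeta$ as in Lemma \ref{lem:barrier}. Since $\B\le\B_1$ everywhere, that lemma gives \eqref{gain}.

Otherwise $\B(z,\xi)=\B_2(z,\xi)$ and $\psi(z)>\eta$. We take for $\zeta$ a smooth function of $\psi(z_\tau)$, equal to $1$ where $\psi(z_\tau)\ge\eta/2$ and to $0$ where $\psi(z_\tau)\le\eta/4$. Then $\B(z_\tau,X(\tau))\le\B_2(z_\tau,\xi)$ on $J$. Indeed, $X=\xi$ where $\psi(z_\tau)>\eta$, and \eqref{glue} applies elsewhere. So the integral in \eqref{gain} is at most $|\xi|^\beta\I_\theta\Theta(z)\le-|\xi|^\beta$. This proves \eqref{gain}, since now $\psi(z)\approx d\approx1$.

In both cases Lemma \ref{lem:transport} shows, with constants independent of $K$, that
\begin{equation}\label{mu}
\mu=0\ \text{ for }|\tau|\le cd,\qquad|\mu'|\le Cr,\qquad\|X(\tau)\|_{z_\tau}\le C\|\xi\|_z .
\end{equation}

\smallskip
\emph{Step 5: conclusion.} For $K$ large we have $|\mu'|\le1/2$. Put $v_\pm(\tau)=v_\varepsilon(z_\tau\pm X(\tau))$. The changes of variables $\tau\mapsto\tau\pm\mu(\tau)$ give
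\[
\I_\theta v_\varepsilon(z\pm\xi)=\int_\R[v_\pm(\tau)-v_\pm(0)]\,j_\pm k\,d\tau,\qquad j_\pm\coloneqq(1\pm\mu')\Big(1\pm\frac\mu\tau\Big)^{-1-2s}.
\]
Therefore the left-hand side of \eqref{three} equals $\int_\R[\Psi(\tau)-\Psi(0)]k\,d\tau-E$, where
\[
\Psi(\tau)=2v^\varepsilon(z_\tau)-v_+(\tau)-v_-(\tau),\qquad E=\sum_\pm\int_\R[v_\pm(\tau)-v_\pm(0)](j_\pm-1)k\,d\tau .
\]
For $\tau\in J$, maximality gives $\Psi(\tau)-\Psi(0)\le K[\B(z_\tau,X)-\B(z,\xi)]$. For $\tau\notin J$ the same holds up to $o(1)$, because there $\Psi(\tau)=o(1)$ while $\Psi(0)\ge K\B(z,\xi)$.

By \eqref{mu} we have $j_\pm=1$ for $|\tau|\le cd$, and also $|j_\pm-1|\le Cr$ and $|j_++j_--2|\le Cr^2$. Hence
\[
|E|\le C\int_{|\tau|>cd}\Big\{r\big(|v_+-v_-|(\tau)+|v_+-v_-|(0)\big)+r^2\big(|v_-(\tau)|+|v_-(0)|\big)\Big\}k\,d\tau .
\]
Here $v_\varepsilon$ can be replaced by $v$ at the cost of $o(1)$. By \eqref{mu} we also have $r(z_\tau,X)\le Cr\,(\psi(z)/\psi(z_\tau))^{1/2}$. So, by \eqref{first} and \eqref{zero}, the expression in braces is at most
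\[
Cr^\beta\big[\psi^s(z)+\psi^s(z_\tau)+\psi^{1/2}(z)\,\psi^{s-1/2}(z_\tau)\big].
\]
Lemma \ref{lem:powers}(i) now gives $|E|\le C\psi(z)^sr^\beta d^{-2s}+o(1)$.

Finally, $|\xi|^2\le Cr^2\le C\psi(z)^sr^\beta d^{-2s}$. Thus \eqref{three} and \eqref{gain} yield
\[
(cK-C)\,\psi(z)^sr^\beta d^{-2s}\le o(1).
\]
For $K$ large this is a contradiction as $\varepsilon\to0$, because $(z,\xi)$ stays in a fixed compact subset of $\Omega\times(\R^N\setminus\{0\})$.
\end{proof}

We record some consequences. Let $\dd(z)\coloneqq\operatorname{dist}(z,\partial\Omega)$. For $z\notin\partial\Omega$, $h\in\R^N$ and $\beta\in(1,2)$,
\begin{equation}\label{global}
|v(z+h)-v(z)|\le C|h|\,\dd(z)^{s-1},\qquad\delta v(z,h)\ge-C|h|^\beta\dd(z)^{s-\beta}.
\end{equation}
In $\Omega$ this follows from Proposition \ref{prop:semi}. If $z\notin\Omega$, it holds because $|v(z\pm h)|\le C|h|^s$, and $v(z\pm h)=0$ unless $|h|\ge\dd(z)$.

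Next, let $\varphi$ be continuous on a convex set and satisfy $\delta\varphi(\cdot,h)\ge-A|h|^\beta$ with $\beta>1$. By dyadic subdivision (see \cite[Section 2.1]{CaSi}),
\begin{equation}\label{AC}
\varphi((1-t)x+ty)\le(1-t)\varphi(x)+t\varphi(y)+CA\,t(1-t)|x-y|^\beta,\qquad 0\le t\le1 .
\end{equation}
Hence at every interior point $x$ there is a vector $p_x$, equal to the gradient when the gradient exists, such that
\begin{equation}\label{support}
\varphi(y)\ge\varphi(x)+p_x\cdot(y-x)-CA|y-x|^\beta .
\end{equation}

For the rest of this section, and in the next two, we fix a compact set $\mathcal K\subset\Omega$ and $\rho\in(0,1/10)$ with $\operatorname{dist}(\mathcal K,\partial\Omega)\ge20\rho$. Constants may now depend on them. Let $U$ be the $10\rho$-neighborhood of $\mathcal K$. Lines through points of $U$ cross $\partial\Omega$ uniformly transversally, so along them $\dd(z_\tau)\ge c\min|\tau-\tau_\pm|$. After rescaling $\tau$, this gives
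\begin{equation}\label{lines}
\int_{|\tau|>\rho}\dd(x+\tau\theta)^a\,k\,d\tau\le C\qquad\text{for }x\in U,\ |\theta|\le1,\ -1<a\le0 .
\end{equation}

We split the equation at a scale $\lambda>0$ by setting
\[
S_\lambda(x,\theta)\coloneqq\int_0^\lambda\delta v(x,\tau\theta)\,k\,d\tau,\qquad G_\lambda(x,\theta)\coloneqq q(x,\theta)-\int_\lambda^\infty\delta v(x,\tau\theta)\,k\,d\tau .
\]
Note that $G_\lambda(x,t\theta)=t^{2s}G_{t\lambda}(x,\theta)$ for $t>0$, and likewise for $S_\lambda$. The second part of the next lemma is the tilting inequality.

\begin{lemma}\label{lem:tilt}
Let $\max\{1,2s\}<\beta<2$.
\begin{enumerate}[(i)]
\item $\I_\theta v(x)\le q(x,\theta)$ for all $x\in\Omega$ and all $\theta$. Equivalently, $S_\lambda\le G_\lambda$.
\item There is $c_0>0$ such that, if $\operatorname{dist}(x,\mathcal K)\le\rho$, $0<\lambda|\theta|\le\rho$ and $|e|\le c_0|\theta|$, then
\[
G_\lambda(x,\theta+e)+G_\lambda(x,\theta-e)\le2G_\lambda(x,\theta)+C|e|^\beta|\theta|^{2s-\beta}.
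\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The points where a paraboloid touches $v$ from below are dense. So the claim follows from (V1) and Fatou's lemma, which applies by \eqref{global} because $\beta>2s$.

(ii) By homogeneity we may take $|\theta|=1$. Write $z_\tau=x+\tau\theta$. Since $q\in\mathcal C^2$, we have to prove that
\[
\int_{|\tau|>\lambda}\delta v(z_\tau,\tau e)\,k\,d\tau\ge-C|e|^\beta .
\]
Let $0\le\chi\le1$ be smooth, with $\chi=0$ on $(-\infty,\rho]$ and $\chi=1$ on $[2\rho,\infty)$. The part of the integral with weight $1-\chi(|\tau|)$ satisfies the bound by \eqref{global}. By symmetry, it remains to treat $\int\delta v(z_\tau,\tau e)w(\tau)\,d\tau$, where $w=\chi k$.

Choose the constant $\nu=O(|e|)$ for which $X(\tau)\coloneqq\tau e+\nu\theta$ is tangent to $\partial\Omega$ at $z_{\tau_+}$ when $\tau=\tau_+$. Since $x+(\tau\pm\nu)(\theta\pm e)=z_\tau\pm X+\nu e$, we have
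\[
\int v(z_\tau\pm\tau e)\,w(\tau)\,d\tau=\int v(z_\tau\pm X+\nu e)\,w(\tau\pm\nu)\,d\tau .
\]
All the integrands vanish for large $\tau$, and the curves $\tau\mapsto z_\tau\pm X(\tau)$ are lines through $U$. By \eqref{global} and transversality, dropping $\nu e$ costs $O(|e|^2)$. For the same reason,
\[
\nu\int[v(z_\tau+X)-v(z_\tau-X)]\,w'\,d\tau=O(|e|^2).
\]
Expanding $w(\tau\pm\nu)$, we obtain
\[
\int\delta v(z_\tau,\tau e)\,w\,d\tau=\int\delta v(z_\tau,X)\,w\,d\tau+O(|e|^2).
\]
For $\tau\ge\tau_+$ the last integrand vanishes, as the three points lie on or beyond the tangent hyperplane. For $0<\tau<\tau_+$ we have $|\psi_X(z_\tau)|\le C|e|(\tau_+-\tau)\le C|e|\psi(z_\tau)$, and so $\|X\|_{z_\tau}\le C|e|$. By \eqref{semi}, $\delta v(z_\tau,X)\ge-C|e|^\beta\psi^{s-\beta/2}(z_\tau)$. This power of $\psi$ is integrable, and the proof is complete.
\end{proof}

\section{Classical solutions in every dimension}\label{sec:EK}

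Until the final paragraph of this section we assume $s\ge1/2$, and we take $\beta=1+s$. Constants that depend only on $N$ and $s$ are denoted by $C_*$. Fix a point of $\mathcal K$ and take it as the origin.

We first replace $v$ by a convex function. On $B_{4\rho}$ the function $v$ satisfies \eqref{AC} and \eqref{support}, with bounded $p_x$ and with some constant $C_0$ in place of $CA$. Put
\begin{gather*}
\tilde v(y)\coloneqq v(y)-v(0)-p_0\cdot y,\\
\bar v(y)\coloneqq\sup_{x\in B_{3\rho}}\big\{\tilde v(x)+(p_x-p_0)\cdot(y-x)-2C_0|x|^\beta\big\}.
\end{gather*}
The function $\bar v$ is convex, nonnegative and Lipschitz in $\R^N$. Since $|y-x|^\beta\le2|y|^\beta+2|x|^\beta$, it satisfies
\begin{equation}\label{vbar}
|\bar v(y)-\tilde v(y)|\le2C_0|y|^\beta\qquad\text{in }B_{3\rho}.
\end{equation}

For $r>0$ define
\[
\Phi_r(\eta)\coloneqq\int_0^r\big[\bar v(\tau\eta)+\bar v(-\tau\eta)\big]k\,d\tau .
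\]
This is an even convex function of $\eta$. It is nondecreasing in $r$, and $\Phi_r(t\eta)=t^{2s}\Phi_{tr}(\eta)$. By \eqref{vbar} and Lemma \ref{lem:tilt}(i),
\begin{equation}\label{PhiG}
\Phi_r(\eta)\le G_r(0,\eta)+Cr^{1-s}|\eta|^\beta\qquad\text{if }r|\eta|<3\rho .
\end{equation}
In particular $\Phi_\rho\le C$ in $\overline B_1$. Since $\bar v$ is Lipschitz and $s\ge1/2$, we can multiply $v$ and $q$ by a fixed positive constant and assume that
\begin{equation}\label{start}
\Phi_r\le\max\{1,r\}^{1-s}\quad\text{in }\overline B_1,\qquad\text{for all }r>0 .
\end{equation}

Set $L=2N$ and $\lambda_1=L^{-3/(1-s)}$. For a convex body $K=-K$, let $\|\cdot\|$ be the norm with unit ball $K$, and let $R_K\coloneqq\max_K|\eta|$. The next lemma finds a direction in which the solution is much flatter at a smaller scale.

\begin{lemma}\label{lem:flat}
There are $\lambda_0=\lambda_0(N,s)\in(0,\lambda_1)$ and $\varepsilon_1>0$ with the following property. Suppose that $K\supset B_1$, that $r^{1-s}R_K^3\le\varepsilon_1$, and that
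\begin{equation}\label{growth}
\Phi_{Rr}\le L^{2s}R^{1-s}\quad\text{in }K,\qquad\text{for all }R\ge1 .
\end{equation}
Then there are $r'\in[\lambda_0r,\lambda_1r]$ and $\theta\in\partial K$ such that $G_{r'}(0,L\theta)\le1/4$.
\end{lemma}

\begin{proof}
We take $\varepsilon_1<\rho$, so that $r\le1$ and $rR_K<\rho$.

\smallskip
\emph{Step 1: a good scale.} By John's theorem there is a Euclidean norm $|\cdot|_*$ with $|\eta|_*\le\|\eta\|\le\sqrt N|\eta|_*$. Hence there are $\eta_1,\dots,\eta_N\in K$ such that $K\subset\operatorname{conv}\{\pm N\eta_i\}$. By convexity,
\[
W(t)\coloneqq\max_{\|\eta\|\le2t}\bar v(\eta)\le\sum_i\big[\bar v(2Nt\eta_i)+\bar v(-2Nt\eta_i)\big].
\]
So \eqref{growth} gives $\int_0^{Rr}Wk\,d\tau\le C_*R^{1-s}$ for $R\ge1$. Let
\[
b(t)\coloneqq\int_t^\infty\frac t\tau\,W(\tau)\,k\,d\tau .
\]
By Fubini's theorem and a dyadic decomposition,
\[
\int_0^rb(t)\,\frac{dt}t=\int_0^\infty\min\Big\{1,\frac r\tau\Big\}W k\,d\tau\le C_* .
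\]
Therefore there is $t\in[L\lambda_0r,L\lambda_1r]\subset(0,r]$ such that
\begin{equation}\label{goodscale}
b(t)\le\frac{C_*}{\log(\lambda_1/\lambda_0)} .
\end{equation}
Since $W$ is nondecreasing, we also have $W(t)t^{-2s}\le C_*b(t)$.

\smallskip
\emph{Step 2: a contact point.} Let $\widetilde W(\tau)\coloneqq W(\tau)+C(\tau R_K)^\beta$. By \eqref{vbar}, if $C$ is large and $\tau R_K\le\rho$, then $|\tilde v|\le\widetilde W(\tau)$ on $\{\|\eta\|\le2\tau\}$. Let $y$ maximize
\[
\tilde v(y)-2N\widetilde W(t)\,|y|_*^2/t^2\qquad\text{over }\|y\|\le2t .
\]
This function vanishes at $0$ and is negative where $\|y\|\ge t$. Hence $\|y\|<t$, and
\[
\delta v(y,\tau\eta)\le4N\widetilde W(t)\,\tau^2/t^2\qquad\text{for }\eta\in K,\ 0\le\tau\le t .
\]
By (V2) and homogeneity, there is $\theta\in\partial K$ with
\begin{equation}\label{aty}
G_t(y,\theta)\le S_t(y,\theta)\le C_*\widetilde W(t)\,t^{-2s}.
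\end{equation}

\smallskip
\emph{Step 3: back to the origin.} We have
\[
G_t(0,\theta)-G_t(y,\theta)=q(0,\theta)-q(y,\theta)+\int_t^\infty\big[\delta v(y,\tau\theta)-\delta v(0,\tau\theta)\big]k\,d\tau .
\]
The difference of the values of $q$ is at most $C|y|R_K^{2s}\le CtR_K^{1+2s}$. The same bound holds for the part of the integral where $\tau>\rho/R_K$. This follows from \eqref{global} and from \eqref{lines} applied to $\theta/R_K$.

For $t\le\tau\le\rho/R_K$, apply \eqref{AC} on the segment from $\pm\tau\theta$ to $\pm\tau\theta+(\tau/t)y$. Enlarging the constant in $\widetilde W$ if necessary, we get
\[
\tilde v(\pm\tau\theta+y)-\tilde v(\pm\tau\theta)\le3\,\frac t\tau\,\widetilde W(\tau).
\]
Also $|\tilde v(y)|\le\widetilde W(t)$, and $\delta\tilde v=\delta v$. Integrating and adding \eqref{aty}, we arrive at
\[
G_t(0,\theta)\le C_*b(t)+Ct^{1-s}R_K^3\le C_*b(t)+C\varepsilon_1 .
\]
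By \eqref{goodscale}, we can fix first $\lambda_0$ and then $\varepsilon_1$ so that the right-hand side is at most $L^{-2s}/4$. Then $r'=t/L$ satisfies $G_{r'}(0,L\theta)=L^{2s}G_t(0,\theta)\le1/4$.
\end{proof}

Repeated use of this lemma alone might improve the same direction forever. The tilting inequality rules this out.

\begin{proof}[Proof of Theorem \ref{thm:EK}]
Let $\kappa=1-2s/\beta\in(0,1)$, and let $c_1\le\min\{c_0,1\}$ be a small constant. We construct scales $r_j$ and symmetric convex bodies $K_j$, with $R_j\coloneqq R_{K_j}$, such that:
\begin{enumerate}[(a)]
\item $\Phi_{r_j}\le1$ in $K_j$, and \eqref{growth} holds for $(r_j,K_j)$;
\item $B_1\subset K_j\subset\overline B_{L^j}$ and $|K_j|\ge2^j|B_1|$;
\item $K_j$ contains the ball of radius $c_1R_j^\kappa$ centered at the origin;
\item $\lambda_0r_{j-1}\le r_j\le\lambda_1r_{j-1}$ if $j\ge1$.
\end{enumerate}
By \eqref{start} we can begin with $K_0=\overline B_1$ and any small $r_0$. By (b), (d) and the choice of $\lambda_1$, we have $r_j^{1-s}R_j^3\le r_0^{1-s}$. So Lemma \ref{lem:flat} applies at every step if $r_0$ is small.

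Given $(r_j,K_j)$, let $r_{j+1}=r'$ and $\theta$ be as in that lemma, and put $\theta'=L\theta$. Note that $|\theta'|\ge1$. If $|e|\le c_1|\theta'|^\kappa$, then \eqref{PhiG} and Lemma \ref{lem:tilt}(ii) give
\[
\tfrac12\big[\Phi_{r'}(\theta'+e)+\Phi_{r'}(\theta'-e)\big]\le\tfrac14+Cc_1^\beta+Cr_0^{1-s}\le1,
\]
once $c_1$ and $r_0$ are fixed small enough. As $\Phi_{r'}$ is convex and even, this implies both $\Phi_{r'}(\theta')\le1$ and $\Phi_{r'}(e)\le1$. Hence $\Phi_{r_{j+1}}\le1$ in
\[
K_{j+1}\coloneqq\operatorname{conv}\big(K_j\cup\{\pm\theta'\}\cup\overline B_{c_1|\theta'|^\kappa}\big).
\]

We check the remaining properties. Since $c_1|\theta'|^\kappa\le Lc_1R_j^\kappa$, we have $K_{j+1}\subset LK_j$. Moreover $R_{j+1}=\max\{R_j,|\theta'|\}$, which gives (c).

Let $A$ be the $(N-1)$-dimensional measure of the projection of $K_j$ onto $\theta^\perp$. The longest chord of $K_j$ parallel to $\theta$ is the central one, so $|K_j|\le2|\theta|A$. The length of the chords of $K_{j+1}$ parallel to $\theta$ is a concave function on a larger projection, and it is at least $2L|\theta|$ at the origin. Comparison with a cone gives $|K_{j+1}|\ge2L|\theta|A/N\ge2|K_j|$. This proves (b).

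Finally, let $\eta\in K_{j+1}$, $R\ge1$ and $\lambda=r_{j+1}/r_j$. Then
\[
\Phi_{Rr_{j+1}}(\eta)=L^{2s}\,\Phi_{LR\lambda r_j}(\eta/L),\qquad\eta/L\in K_j .
\]
This is at most $L^{2s}$ if $LR\lambda\le1$. Otherwise it is at most $L^{4s}(LR\lambda)^{1-s}\le L^{2s}R^{1-s}$. This proves (a) and completes the construction.

By (b), $R_j\ge2^{j/N}$. So by (c), $K_j$ contains the ball of radius $\sigma_j=c_12^{j\kappa/N}$. Since $\bar v$ is nondecreasing along rays, (a) gives $\bar v(r_j\eta/2)\le C_*r_j^{2s}$ for $|\eta|\le\sigma_j$. With $t_j=r_j\sigma_j/2$, this reads
\[
\max_{\overline B_{t_j}}\bar v\le C\,t_j^{2s}\,2^{-2sj\kappa/N},\qquad\text{where }\lambda_0\le t_{j+1}/t_j\le1/2 .
\]
Thus $\bar v(y)\le C|y|^{2s+\alpha}$ for $|y|\le t_0$, where
\[
\alpha=\min\Big\{1-s,\ \frac{2s\kappa\log2}{N\log(1/\lambda_0)}\Big\}.
\]
By \eqref{vbar}, $|v(y)-v(0)-p_0\cdot y|\le C|y|^{2s+\alpha}$. The constants are uniform over the points of $\mathcal K$, and $\mathcal K$ is arbitrary. Hence $v\in\mathcal C^{1,2s-1+\alpha}_{\rm loc}(\Omega)$.

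Now let $s\in(0,1)$ be arbitrary. By \eqref{lip}, $v$ is locally Lipschitz, so in all cases its regularity exceeds $2s$. By dominated convergence, $\I_\theta v(x)$ is finite and continuous in $(x,\theta)$. The continuous function $\max_{|\theta|=1}\{\I_\theta v-q(\cdot,\theta)\}$ is nonpositive by Lemma \ref{lem:tilt}(i), and it is nonnegative on a dense set by (V2). So it vanishes in $\Omega$.
\end{proof}

\section{Optimal regularity in the plane}\label{sec:plane}

In this section $N=2$ and $s\in(0,1)$. We call $\theta\in\R^2$ \emph{optimal} at $x$ if $\I_\theta v(x)=q(x,\theta)$. By Theorem \ref{thm:EK}, every point of $\Omega$ has an optimal unit vector. All its multiples, including $0$, are optimal as well.

We fix, in this order, exponents $\epsilon\in(0,1)$, $\beta\in(1+s,2)$ and $\gamma$ such that
\begin{equation}\label{exponents}
2s\epsilon\le\min\Big\{(1-\epsilon)(2-2s),\frac s2\Big\},\quad2-\beta\le\epsilon(1-s),\quad s<\gamma<\min\{2s,\beta-1\}.
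\end{equation}
The first lemma says that $v$ is regular, on average, along an optimal line.

\begin{lemma}\label{lem:average}
Let $\operatorname{dist}(x,\mathcal K)\le\rho$, let $\theta$ be optimal at $x$ with $1/2\le|\theta|\le1$, and let $|e|\le c_0/2$. Then, with $z_\tau=x+\tau\theta$,
\[
\int_{|\tau|<\rho}|\delta v(z_\tau,\tau e)|\,k\,d\tau\le C|e|^\beta,\qquad\int_\R|\delta v(z_\tau,\tau e)|\,k\,d\tau\le C|e|^{1+s/2}.
\]
\end{lemma}

\begin{proof}
Since $S_\rho(x,\theta)=G_\rho(x,\theta)$, Lemma \ref{lem:tilt} gives
\[
\int_{|\tau|<\rho}\delta v(z_\tau,\tau e)\,k\,d\tau=S_\rho(x,\theta+e)+S_\rho(x,\theta-e)-2S_\rho(x,\theta)\le C|e|^\beta .
\]
By \eqref{global}, the negative part of the integrand has integral at most $C|e|^\beta$. This proves the first bound.

In the same way, the integral over $\R$ without absolute values is at most
\[
q(x,\theta+e)+q(x,\theta-e)-2q(x,\theta)\le C|e|^2 .
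\]
The integrand vanishes for large $|\tau|$. Its negative part on $|\tau|>\rho$ is controlled by \eqref{global} with exponent $1+s/2$, and by \eqref{lines}. This proves the second bound.
\end{proof}

The second lemma turns second differences into oscillations of the derivative.

\begin{lemma}\label{lem:osc}
Let $\varphi$ be a Lipschitz function on $[-t,t]$ with $\delta\varphi(\cdot,h)\ge-A|h|^b$, where $1<b<2$. Then, at points of differentiability,
\begin{gather*}
\varphi'(a)-\varphi'(a')\le CA|a-a'|^{b-1}\qquad\text{if }a<a',\\
|\varphi'(a)-\varphi'(a')|\le C\big(|\delta\varphi(0,t)|/t+At^{b-1}\big)\qquad\text{if }|a|,|a'|\le t/2 .
\end{gather*}
\end{lemma}

\begin{proof}
The first bound follows by adding \eqref{support} at $a$ and at $a'$. For the second, subtract from $\varphi$ the affine function given by \eqref{support} at $0$. Then $\varphi\ge-CAt^b$ on $[-t,t]$, and so $\varphi(\pm t)\le\delta\varphi(0,t)+CAt^b$. Now use \eqref{support} at $a$ and at $a'$, with $y=\pm t$.
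\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Fix $x_0\in\mathcal K$ and a unit vector, which after a rotation is $e_2$. For $0<h<\rho$, $x\in\R^2$ and $D\in\R$, set $y=x-De_2$ and
\[
\Delta_h(x,D)\coloneqq\frac{v(x)-v(x-he_2)}h-\frac{v(y+he_2)-v(y)}h .
\]
Let $Q=\{(x,D)\colon|x-x_0|\le2\rho,\ |D|\le3\rho\}$. By \eqref{global} and Lemma \ref{lem:osc}, there is $C_0$ such that in $Q$
\begin{equation}\label{basic}
|\Delta_h|\le C_0,\qquad\text{and}\qquad\Delta_h(x,D)\le C_0|D-h|^{\beta-1}\ \text{ if }D\le h .
\end{equation}

\smallskip
\emph{Step 1: the barrier.} Let $\I$ denote the one-dimensional operator with kernel $k$. On $\{D>0\}$ we have $\I(D_+^s)=0$ and $\I(D_+^\gamma)=cD^{\gamma-2s}$ with $c>0$; see \cite[Lemma 2.3]{BGSi}. By homogeneity, $\I(D_-^\gamma)=CD^{\gamma-2s}$ there. So we can fix $C_1$ such that, for every $M$,
\[
\phi(D)\coloneqq MD_+^s+C_0D_-^\gamma-C_1D_+^\gamma\qquad\text{satisfies}\qquad\I\phi\le0\ \text{ on }\{D>0\}.
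\]
We take $M\ge2C_1$, so that $\phi(D)\ge\frac M2D_+^s+C_0D_-^\gamma$ for $|D|\le1$. We claim that, for $M$ large and independent of $h$,
\begin{equation}\label{claim}
\Delta_h(x,D)-\phi(D)-C_0\rho^{-2}|x-x_0|^2\le C_0h^\gamma\qquad\text{in }Q .
\end{equation}

Suppose not, and let $(x,D)$ be a maximum point of the left-hand side. By \eqref{basic},
\[
|x-x_0|<\rho,\qquad h<D\le(2C_0/M)^{1/s}\le\rho,\qquad\Delta_h(x,D)\ge\phi(D).
\]

\smallskip
\emph{Step 2: two optimal lines.} We choose optimal vectors $\theta_1$ at $x$ and $\theta_2$ at $y$ with the same first component and with $\max|\theta_i|=1$. If exactly one of the two optimal lines is vertical, this is achieved by scaling the other vector to $0$. Changing both signs if necessary, we have
\[
\theta_1-\theta_2=\omega e_2,\qquad0\le\omega\le2 .
\]
This is the only place where we use $N=2$. Put $z_\tau=x+\tau\theta_1$ and $\varrho=\sqrt D+\omega$. Note that $y+\tau\theta_2=z_\tau-(D+\omega\tau)e_2$.

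We use the equation at $x$ and at $y$, and Lemma \ref{lem:tilt}(i) at $x-he_2$ and at $y+he_2$. This gives
\begin{multline}\label{lower}
\int_\R\big[\Delta_h(z_\tau,D+\omega\tau)-\Delta_h(x,D)\big]k\,d\tau\\
\ge\frac{q(x,\theta_1)-q(x-he_2,\theta_1)}h-\frac{q(y+he_2,\theta_2)-q(y,\theta_2)}h\ge-C\varrho .
\end{multline}
The last inequality holds because $q\in\mathcal C^2$ if $\omega\le1/2$, and because $q$ is Lipschitz in $x$ if $\omega>1/2$.

Let $0<\ell\le\rho$, to be chosen, and set
\[
\bar D\coloneqq D+\omega\ell\le1,\qquad T\coloneqq\int_{|\tau|>\ell}\Delta_h(z_\tau,D+\omega\tau)\,k\,d\tau .
\]
For $|\tau|\le\ell$ we use the maximality of $(x,D)$, and for $|\tau|>\ell$ we use $\Delta_h(x,D)\ge\phi(D)$. The left-hand side of \eqref{lower} is then at most
\[
\omega^{2s}\I\phi(D)-\int_{|\tau|>\ell}\phi(D+\omega\tau)\,k\,d\tau+C\ell^{2-2s}+T .
\]
We have $D+\omega\tau\ge\bar D$ for $\tau>\ell$, and $|D+\omega\tau|\le\bar D|\tau|/\ell$ for $|\tau|>\ell$. Hence the integral of $\phi$ is at least $(cM\bar D^s-C\bar D^\gamma)\ell^{-2s}$. For $M$ large we conclude that
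\begin{equation}\label{key}
cM\bar D^s\ell^{-2s}\le C\varrho+C\ell^{2-2s}+T .
\end{equation}

\smallskip
\emph{Step 3: the case $\varrho\ge\varrho_0$.} Here $\varrho_0$ is a small constant, independent of $M$ and $h$, determined by Step 4. We take $\ell=\rho$. By \eqref{global},
\begin{equation}\label{crude}
|\Delta_h(z_\tau,D+\omega\tau)|\le C\dd(x+\tau\theta_1)^{s-1}+C\dd(y+\tau\theta_2)^{s-1}.
\end{equation}
So $T\le C$ by \eqref{lines}. Since $\bar D\ge c\varrho_0^2$, inequality \eqref{key} fails for $M$ large.

\smallskip
\emph{Step 4: the case $\varrho<\varrho_0$.} We take $\ell=\varrho^{1-\epsilon}$. For $\varrho_0$ small we have $\ell\le\rho$, $|\theta_i|\ge1/2$ and
\begin{equation}\label{Dbar}
\varrho^2/2\le\bar D\le2\varrho\ell .
\end{equation}
We tilt the first line by $e\coloneqq(4\bar D/\ell)e_2$, so that $|e|\le8\varrho\le c_0/2$. For $|\tau|\ge\ell$, the four points appearing in $\Delta_h(z_\tau,D+\omega\tau)$ lie on the vertical line through $z_\tau$. Their distance from $z_\tau$ is at most $2D+\omega|\tau|\le|\tau e|/2$. By Lemma \ref{lem:osc} and \eqref{global}, for $b\in(1,2)$,
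\begin{equation}\label{fine}
|\Delta_h(z_\tau,D+\omega\tau)|\le C\frac{|\delta v(z_\tau,\tau e)|}{|\tau e|}+C|\tau e|^{b-1}\dd(z_\tau)^{s-b}\qquad\text{if }\dd(z_\tau)\ge2|\tau e| .
\end{equation}

For $\ell<|\tau|<\rho$ we use \eqref{fine} with $b=\beta$ and the first bound of Lemma \ref{lem:average}. This part of $T$ is at most $C|e|^{\beta-1}/\ell\le C\bar D^{\beta-1}\ell^{-\beta}$. By \eqref{Dbar} and \eqref{exponents},
\[
\frac{\bar D^{\beta-1}\ell^{-\beta}}{\bar D^s\ell^{-2s}}\le C\varrho^{\beta-1-s}\ell^{s-1}=C\varrho^{\beta-2+\epsilon(1-s)}\le C .
\]

For $|\tau|>\rho$, only a bounded range of $\tau$ contributes to $T$. Where $\dd(z_\tau)\ge2|\tau e|$, we use \eqref{fine} with $b=1+s/2$, the second bound of Lemma \ref{lem:average}, and \eqref{lines}. The contribution is at most $C\varrho^{s/2}$. By transversality, the remaining values of $\tau$ form a set of measure at most $C\varrho$. By \eqref{crude}, their contribution is at most $C\varrho^s$.

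Thus \eqref{key} becomes
\[
(cM-C)\,\bar D^s\ell^{-2s}\le C\varrho^{s/2}+C\varrho^{(1-\epsilon)(2-2s)}\le C\varrho^{2s\epsilon}.
\]
But $\bar D^s\ell^{-2s}\ge c\varrho^{2s\epsilon}$ by \eqref{Dbar}. This is a contradiction for $M$ large, and \eqref{claim} is proved.

\smallskip
\emph{Step 5: conclusion.} Take $x=x_0$ in \eqref{claim} and let $h\to0$. Together with the first bound of Lemma \ref{lem:osc}, this gives
\[
|\partial_2v(x_0)-\partial_2v(x_0-De_2)|\le CD^s,\qquad0<D\le3\rho,
\]
whenever both derivatives exist. The constant is uniform with respect to $x_0\in\mathcal K$ and to the direction. Since $v$ is locally Lipschitz and $\mathcal K$ is arbitrary, integration along lines gives $|\delta v(x,\xi)|\le C|\xi|^{1+s}$ locally uniformly in $\Omega$. By the characterization of H\"older spaces through second differences, $v\in\mathcal C^{1,s}_{\rm loc}(\Omega)$.
\end{proof}

\section{Sharpness of the exponent}\label{sec:example}

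We construct a radial solution for which the radial direction is minimizing inside the unit ball, and the tangential directions are minimizing outside it.

\begin{proof}[Proof of Theorem \ref{thm:example}]
After a translation and a dilation, we may assume that $\overline B_1\subset\Omega$. For $|\theta|=1$ we write
\[
\varrho=|x|^2,\qquad T=\langle x,\theta\rangle^2\in[0,\varrho],\qquad Q=3\varrho T-(1-s)T^2 .
\]
Let $W_j^R(x)\coloneqq\mathsf c_{s+j}^{-1}(R-|x|^2)_+^{s+j}$ for $j=1,2$. The restriction of $R-|\cdot|^2$ to the line through $x$ with direction $\theta$ is a parabola with maximum $R-\varrho+T$. So \eqref{dyda} gives, for $\varrho<R$,
\begin{equation}\label{poly}
\I_\theta W_1^R=-(R-\varrho)+2sT,\qquad\I_\theta W_2^R=-(R-\varrho)^2+4sRT-\frac{4s}3Q .
\end{equation}

Put $w\coloneqq W_1^1-W_2^1$. Since $\mathsf c_{s+2}/\mathsf c_{s+1}=(s+2)/2>1$, we have $w\ge0$. Moreover, $w$ is $\mathcal C^{1,s}$, and it is not $\mathcal C^{1,\gamma}$ near $\partial B_1$ for any $\gamma>s$. By \eqref{poly},
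\[
\I_\theta w=-\varrho(1-\varrho)-2sT+\frac{4s}3Q\qquad\text{in }B_1 .
\]

Let $b=\frac{4s}3+\frac1{2+s}$ and $R_0>\max_{\overline\Omega}|x|^2$. Choose $\chi_1,\chi_2\in\mathcal C_c^\infty(R_0,\infty)$ with
\[
\int\chi_2\,dR=-\frac{3b}{4s},\qquad2s\int\chi_1\,dR+4s\int R\chi_2\,dR=-(1+2s),
\]
and define
\[
g\coloneqq\int\big[\chi_1(R)W_1^R+\chi_2(R)W_2^R\big]\,dR .
\]
As a function of $\varrho$ this is a convolution with smooth kernels, so $g\in\mathcal C_c^\infty(\R^N)$. By \eqref{poly}, there is a polynomial $f$ in $|x|^2$ such that
\[
\I_\theta g=f-(1+2s)T+bQ\qquad\text{in }\Omega .
\]

Let $u\coloneqq g-w$, which equals $g$ outside $\Omega$. We check that $\min_\theta\I_\theta u=f$ in $\Omega$.

\smallskip
\emph{Case 1: $|x|\le1$.} Here
\[
\I_\theta u-f=\varrho(1-\varrho)-T+\frac{3\varrho T-(1-s)T^2}{2+s}.
\]
This is a concave function of $T\in[0,\varrho]$. It is nonnegative at $T=0$ and vanishes at $T=\varrho$. So its minimum is zero.

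\smallskip
\emph{Case 2: $|x|>1$.} Let $p=\varrho-T$ be the squared distance from the line to the origin. Then
\begin{equation}\label{outside}
\I_\theta g-f=T\big\{b\,(3p+(2+s)T)-(1+2s)\big\}.
\end{equation}

If $p\ge1$, then $\I_\theta w=0$. The expression in braces is at least $3b-1-2s>0$. Hence $\I_\theta u\ge f$, with equality when $\theta\perp x$.

If $p<1$, we move along the line from its intersection with $\partial B_1$ out to $x$. Then $p$ is constant and $T>0$ increases. The quantity $\I_\theta w$ is nonnegative and nonincreasing along the way, because $w\ge0$ is supported in $\overline B_1$. At the starting point, Case 1 gives $\I_\theta g-f\ge\I_\theta w\ge0$. So the expression in braces in \eqref{outside} is nonnegative there, and $\I_\theta g-f$ increases along the way. Hence $\I_\theta u\ge f$ at $x$.

\smallskip
Thus $u$ is a classical solution of \eqref{problem}, and therefore it is the viscosity solution. Since $g$ is smooth, $u$ has exactly the regularity of $w$.
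\end{proof}

\end{document}
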